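\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\HH}{{\rm HH}}
\newcommand{\tmf}{{\rm tmf}}
\newcommand{\Zp}{\mb Z_{(p)}}
\newcommand{\Mfg}{\mc M_{\rm fg}}

\title{Connective higher real $K$-theory spectra of height $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hopf algebroid of Gorbounov, Hopkins, and Mahowald, which classifies
the curves $y^{p-1}=x^p+a_1x^{p-1}+\cdots+a_p$, is shown to be realized
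at every odd prime by a unique connective $A_\infty$-ring spectrum
$eo_{p-1}$. This spectrum is homotopy commutative, and its homotopy
groups are determined. The result is deduced from an existence and
uniqueness theorem for smooth families of formal groups of height at
most $p-1$.

{\sf MSC: 55P43, 55N22, 55N34 and 14L05}
\end{abstract}

\tableofcontents

\section{Introduction}

The higher real $K$-theory $EO_{p-1}$ of Hopkins and Miller is the
homotopy fixed point spectrum of a maximal finite group, of order
divisible by $p$, acting on a Lubin-Tate spectrum of height $p-1$. At the
primes $2$ and $3$ it is a localization of a much smaller connective
spectrum, namely $ko$ or $\tmf$.

Gorbounov, Hopkins, and Mahowald found an algebraic candidate for the next
terms of this sequence \cite{gorbounov-mahowald,hill-eo4}. Let $p$ be odd,
put $d=p-1$, and consider the curves
\begin{equation}\label{eq:curve}
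y^{d}=f(x)=x^p+a_1x^{p-1}+\cdots+a_p
\end{equation}
together with the substitutions $x\mapsto x+r$. They are classified by the
Hopf algebroid
\[
(A,\Gamma)=(\Zp[a_1,\ldots,a_p],\,A[r]),\qquad |a_i|=2di,\quad |r|=2d.
\]
The differential $dx/y$ defines a formal group law over $A$, and hence a
map of Hopf algebroids $(MU_*,MU_*MU)\to(A,\Gamma)$. Let $\Lambda_*$ be
the $MU_*MU$-comodule algebra of $\Gamma$-primitives in
$A\otimes_{MU_*}MU_*MU$. A spectrum whose complex bordism is $\Lambda_*$
has Adams-Novikov $E_2$-term $\Ext_\Gamma(A,A)$.

For $p=3$ such a spectrum is provided by $\tmf$ \cite{mathew-tmf}. The
problem is whether one exists at the other primes. The hypothetical
solution is called $eo_{p-1}$. It was studied by Hill
\cite{hill-thesis,hill-eo4}, who computed the homotopy groups of $eo_4$ on
the assumption that it exists. To our knowledge no construction has been
published for any $p\geq5$. We give one for all $p$.

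\begin{thm}\label{thm:main}
For every odd prime $p$ there is a connective $p$-local $A_\infty$-ring
spectrum $eo_{p-1}$ with an isomorphism of comodule algebras
\[
MU_*(eo_{p-1})\cong\Lambda_*.
\]
This property determines it up to equivalence of $A_\infty$-ring spectra.
It is homotopy commutative, and $EO_{p-1}$ is a factor of its
$K(p-1)$-localization. There is a complex $X_p$ with $p$ cells such that
$\pi_*(eo_{p-1}\wedge X_p)\cong\Zp[a_1,\ldots,a_{p-1}]$.
\end{thm}

Write $H=\Ext^0_\Gamma(A,A)$ for the ring of translation invariants of
$f$, and $\Delta\in H$ for the discriminant, which has degree $2pd^2$.

\begin{thm}\label{thm:homotopy}
There are classes $\alpha\in\Ext_\Gamma^{1,2d}(A,A)$ and
$\beta\in\Ext_\Gamma^{2,2pd}(A,A)$ with the following properties.
\begin{enumerate}
\item For $s>0$, the group $\Ext^s_\Gamma(A,A)$ has an $\mb F_p$-basis
consisting of the monomials $\alpha^\epsilon\beta^i\Delta^l$ with
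$\epsilon\in\{0,1\}$, $\epsilon+2i=s$, and $l\geq0$.
\item The torsion subgroup of $\pi_*eo_{p-1}$ has an $\mb F_p$-basis
detected by the following classes, with $l\geq 0$:
\[
\beta^i\Delta^{pl}\quad(1\leq i\leq d^2),\qquad
\alpha\beta^i\Delta^l\quad(0\leq i<d,\ l\not\equiv-1\bmod p).
\]
\item The quotient by the torsion subgroup is a subring of $H$. It equals
$H$ except in the degrees $2pd^2l$ with $p\nmid l$, where it is the
subgroup of index $p$ annihilating $\beta$.
\end{enumerate}
\end{thm}

For the calculations at $p=3$ and $p=5$, see \cite{bauer} and
\cite{hill-eo4} respectively.

Our method comes from Lawson and Naumann's work on truncated
Brown-Peterson spectra of height $2$ \cite{lawson-naumann}. They begin
with a prescribed formal group and realize its completion at the top
height by the Goerss-Hopkins-Miller theorem. They attach the lower heights
by obstruction theory, using smoothness to bound the obstruction groups,
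and finish by taking a connective cover. In the present setting the stages
are these:
\begin{itemize}
\item The locus of height $p-1$ is finite, and the completion along it is
realized by homotopy fixed points of Lubin-Tate spectra.
\item The complement of this locus is covered by $p-1$ affine charts.
The heights $0,\ldots,p-2$ are treated simultaneously on each chart, where
smoothness bounds the relevant Hochschild cohomological dimension by $p-1$.
\item All coefficient rings are concentrated in degrees divisible by
$2p-2$. It follows that the charts have $A_\infty$-realizations, and that
the spaces of attaching maps are $(p-2)$-connected. This is just enough to
glue the pieces and to prove that the result is unique.
\item The glued spectrum has no homotopy in the degrees
$-2d^2,\ldots,-1$. This gap is what makes its connective cover have the
correct complex bordism.
\end{itemize}

The first three stages work for any realization problem in the sense of
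Definition~\ref{defn:realization}, and the general result is
Theorem~\ref{thm:general}. In \cite{lawson-naumann} an $E_\infty$-solution
exists exactly when a certain subring is stable under the power operation
$\theta$. Theorem~\ref{thm:general} says that for $A_\infty$-structures, at
heights up to $p-1$, no condition of this kind is needed. We make no claim
here about $E_k$-structures on $eo_{p-1}$ for $k\geq2$.

Several other ideas are borrowed. Rigidifying a diagram through its spaces
of $A_\infty$-maps is the method of Hopkins and Miller \cite{rezk-notes},
following Dwyer and Kan \cite{dwyer-kan}. Playing sparseness against
cohomological dimension is the basis of the algebraicity theorems at large
primes, such as \cite{pstragowski}. Those theorems require $p$ to be at
least of the order of the square of the height, and do not apply here. The
complex $X_p$ appears in \cite{ravenel,hill-thesis,chatham}, and our
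passage from a gap theorem to a bordism calculation is modeled on
\cite{mathew-tmf}. Other approaches to higher real $K$-theory produce
different objects. Behrens and Hopkins \cite{behrens-hopkins} relate
$EO_{p-1}$ to topological automorphic forms when $p\leq7$, and quotients of
norms of Real bordism give connective models at the prime $2$ \cite{bhsz}.

The paper is arranged as follows.

Section~\ref{sec:comodules} recalls the obstruction theory that we use.

Section~\ref{sec:realization} defines realization problems and the cube of
charts attached to one.

Section~\ref{sec:kn} realizes the face of this cube which lies over the top
height.

Section~\ref{sec:obstruction} bounds the obstruction groups on the
remaining charts.

Section~\ref{sec:en} assembles the cube and proves
Theorem~\ref{thm:general}.

Section~\ref{sec:curves} shows that the curves (\ref{eq:curve}), including
the singular ones, define a realization problem, and studies its
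cohomology.

Section~\ref{sec:proof} establishes the gap and proves
Theorems~\ref{thm:main} and \ref{thm:homotopy}.

All spectra and stacks are localized at a fixed odd prime $p$, and $d$
always denotes $p-1$. Sheaves are quasi-coherent. Limits of spectra are
homotopy limits.

\section{Comodules and $A_\infty$-structures}\label{sec:comodules}

In this section we fix notation and record the general results that we
need. Let $E$ be a Lubin-Tate spectrum of height $n$. Let
$\mc M_n\subseteq\Mfg$ be the stack of formal groups of height at most $n$,
with its line bundle $\omega$ of invariant differentials.

\subsection{Sheaves}

Evenly graded $E_*E$-comodules are equivalent to sheaves on $\mc M_n$
\cite{hovey-strickland-comodules,naumann}. A spectrum $R$ therefore
determines sheaves $\mc F_t(R)$, with
$\mc F_{t+2}(R)=\mc F_t(R)\otimes\omega$. We write $\mc F(R)=\mc F_0(R)$
and call $R$ {\em even} if $\mc F_1(R)=0$. If $R$ is $E$-local, the
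Adams-Novikov spectral sequence
\[
H^s(\mc M_n,\mc F_t(R))\Rightarrow\pi_{t-s}R
\]
converges strongly, as does its analogue for maps into $R$
\cite[Section 5]{hovey-strickland}.

We call a stack which is flat and affine over $\mc M_n$ {\em elementary} if
it has the form $[\Spec(S)/\mb G_m]$ for an evenly graded ring $S$, with
$\omega$ corresponding to the shift by $2$. Sheaves on it are evenly graded
$S$-modules. A stack which is flat and affine over an elementary one is
again elementary.

The group $\mu_d$ acts canonically on every formal group over a
$\Zp$-algebra, and it acts on $\omega$ with weight one. A sheaf on
$\mc M_n$ is {\em sparse} if $\mu_d$ acts trivially on it. This says that
the associated $BP_*BP$-comodule lies in degrees divisible by $2d$. A stack
which is affine over $\mc M_n$ is {\em sparse} if the direct image of its
structure sheaf is sparse. If $\mc K$ and $\mc K'$ are complexes of sparse
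sheaves, then $\Ext^*(\mc K,\mc K'\otimes\omega^k)=0$ unless $d\mid k$. The
same holds for modules over a sparse algebra.

\subsection{Obstruction theory}

Let $\mc A$ be a flat commutative algebra on $\mc M_n$. Write
$\HH(\mc A)$ for its cyclic bar complex, and put
\[
\mb L_{\mc A}=\Sigma^{-1}\left(\HH(\mc A)/\mc A\right).
\]
This is the complex of $\mc A$-modules obtained by base change from the
associative cotangent complex $\ker(\mc A\otimes\mc A\to\mc A)$. Given a
map $\phi\colon\mc A\to\mc B$ of commutative algebras, define
\[
D^{s,t}(\mc A,\mc B)=\Ext^s_{\mc A}(\mb L_{\mc A},\mc B\otimes\omega^{t/2})
\]
for even $t$, and $D^{s,t}(\mc A,\mc B)=0$ for odd $t$. The following is the
associative case of Goerss-Hopkins obstruction theory
\cite{goerss-hopkins}, in the form given to it in \cite{pv}.

\begin{thm}\label{thm:gh}
\begin{enumerate}
\item If $D^{t+2,t}(\mc A,\mc A)=0$ for all $t\geq1$, there is an even
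$E$-local $A_\infty$-ring spectrum $R$ with $\mc F(R)\cong\mc A$ as
algebras.
\item Let $R$ and $R'$ be even $E$-local $A_\infty$-ring spectra with
$\mc F(R)=\mc A$ and $\mc F(R')=\mc B$. The space
$\Map_{A_\infty}(R,R')_\phi$ of maps inducing $\phi$ is the limit of a tower
\[
\cdots\to T_2\to T_1\to T_0=*.
\]
The obstruction to lifting a point from $T_{t-1}$ to $T_t$ lies in
$D^{t+1,t}(\mc A,\mc B)$, and a nonempty fiber of $T_t\to T_{t-1}$ has
$i$'th homotopy group $D^{t-i,t}(\mc A,\mc B)$.
\end{enumerate}
\end{thm}

The complexes $\mb L_{\mc A}$ that we meet are far from finitely generated.
We control them by the next lemma, in which complexes are indexed
homologically.

\begin{lem}\label{lem:pd}
Let $S$ be a countable noetherian ring and $K$ a nonnegatively graded
complex of countable $S$-modules. Suppose that, for every prime $\mf p$, the
homology of $K\otimes^L_Sk(\mf p)$ vanishes in degrees above $m$, where
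$m\geq 0$. Then $K$ is equivalent to a complex of projectives in degrees
$0,\ldots,m+1$.
\end{lem}

\begin{proof}
We claim that $H_i(K\otimes^LS/\mf p)=0$ for all $i>m$ and all $\mf p$.
Otherwise, take a maximal $\mf p$ for which this fails. For
$x\notin\mf p$, the module $S/(\mf p,x)$ has a finite filtration by modules
$S/\mf q$ with $\mf q\supsetneq\mf p$. Therefore $x$ acts injectively on
$H_i(K\otimes^LS/\mf p)$ for $i>m$. These groups then embed in
$H_i(K\otimes^Lk(\mf p))=0$, which is a contradiction.

It follows that $K$ has Tor-amplitude in $[0,m]$. Resolve $K$ by countably
generated free modules $P_i$. The cokernel of $P_{m+1}\to P_m$ is flat and
countably presented, so it has projective dimension at most one
\cite{jensen}.
\end{proof}

\section{Realization problems of height $n$}\label{sec:realization}

In this section we describe the families of formal groups that we can
realize, and we cut each of them into simpler pieces.

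\begin{defn}\label{defn:realization}
Let $1\leq n\leq p-1$. A {\em realization problem of height $n$} is an
affine morphism $\mc X\to\mc M_n$, with $\mc X$ a smooth algebraic stack of
finite type and relative dimension $n-1$ over $\Zp$, such that
\begin{itemize}
\item[(a)] at each closed point of characteristic $p$ and height $h$ in a
smooth atlas of $\mc X$, the elements $p,v_1,\ldots,v_{h-1}$ are part of a
regular system of parameters,
\item[(b)] $\mc X$ is sparse, and
\item[(c)] there are sections $g_0,\ldots,g_{n-1}$ of powers of $\omega$ on
$\mc X$ whose common zeros are the points of height $n$, and whose
nonvanishing loci are elementary.
\end{itemize}
Write $\mc A$ for the direct image of $\mc O_{\mc X}$ on $\mc M_n$. A
{\em solution} is an even $E$-local $A_\infty$-ring spectrum $R$ with an
isomorphism of algebras $\mc F(R)\cong\mc A$. An {\em equivalence} of
solutions is an equivalence of $A_\infty$-ring spectra which respects these
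isomorphisms.
\end{defn}

\begin{rmk}
A generalized ${\rm BP}\langle n\rangle$-realization problem in the sense
of \cite[Section 3]{lawson-naumann} gives an example when $n\leq p-1$. Take
the locus of finite height in $[\Spec\,\Zp[v_1,\ldots,v_n]/\mb G_m]$, with
$g_i=v_i$. In that example no point has an automorphism of order $p$. The
curves (\ref{eq:curve}) do have such automorphisms.
\end{rmk}

Fix a realization problem. By (a) and Landweber's criterion, $\mc X$ is flat
over $\mc M_n$. The scheme of isomorphisms between two formal groups of exact
height $h\geq 1$ is a limit of finite \'etale covers of the base
\cite[Appendix A2.2]{ravenel}. Hence the locus $\mc X_h$ of exact height
$h$ is a Deligne-Mumford stack. By (a) it is smooth over $\mb F_p$ of
dimension $n-h$.

In particular $\mc X_n$ is a finite disjoint union of stacks
$[\Spec(k_x)/G_x]$. Here $k_x$ is a finite field over which the point $x$
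and its automorphisms are defined, and $G_x$ is a finite subgroup of the
automorphism group of the pair consisting of $k_x$ and the formal group. Let
$E_x$ be the Lubin-Tate spectrum of this pair. By (a) and
\cite[Proposition 1.1]{lubin-tate}, the complete local ring of $\mc X$ at
$x$ is $\pi_0E_x$. We obtain a flat map
\[
\widehat{\mc X}=\coprod_x\,[\Spec(\pi_0E_x)/G_x]\longrightarrow\mc X,
\]
which is an isomorphism over each infinitesimal neighborhood of $\mc X_n$.
The stack $\widehat{\mc X}$ is affine over $\mc M_n$
\cite[Section 3.1]{hms}, and hence over $\mc X$.

\begin{defn}
Let $P$ be the poset of nonempty subsets of $\{0,\ldots,n-1,\infty\}$, and
let $P_\infty\subseteq P$ consist of those containing $\infty$. For $J\in P$
let $U_J$ be the locus where $g_i\neq0$ for all finite $i\in J$. This locus
is taken in $\widehat{\mc X}$ if $\infty\in J$, and in $\mc X$ otherwise.
Let $\mc A_J$ be the direct image of $\mc O_{U_J}$ on $\mc M_n$.
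\end{defn}

The nerve of $P$ has dimension $n$. Each $U_J$ is sparse, and it is flat and
affine over $\mc X$. It is elementary unless $J=\{\infty\}$.

\begin{lem}\label{lem:cech}
The map from $\mc O_{\mc X}$ to the derived limit over $P$ of the direct
images of the $\mc O_{U_J}$ is an equivalence.
\end{lem}

\begin{proof}
Consider the maps from $\mc O_{\mc X}$ and from $\mc O_{\widehat{\mc X}}$
to their \v Cech complexes for $g_0,\ldots,g_{n-1}$. The assertion is that
these two maps have the same fiber. Each fiber is the local cohomology along
$\mc X_n$, which is unchanged by completion.
\end{proof}

\section{$K(n)$-local realization}\label{sec:kn}

In this section we realize the part of the cube that is indexed by
$P_\infty$. This part is realized by $E_\infty$-ring spectra.

\begin{prop}\label{prop:top}
There is a $P_\infty$-diagram $J\mapsto R_J$ of even $E$-local
$E_\infty$-ring spectra whose image under $\mc F$ is the diagram
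$J\mapsto\mc A_J$. Its initial term is $R_{\{\infty\}}=\prod_xE_x^{hG_x}$.
\end{prop}

\begin{proof}
By the Goerss-Hopkins-Miller theorem \cite[Section 7]{goerss-hopkins}, the
group $G_x$ acts on $E_x$ through $E_\infty$-maps. Each $g_i$ defines an
invariant element of $\pi_*E_x$. Let $g_J$ be the product of the $g_i$ for
finite $i\in J$. The localizations $E_x[g_J^{-1}]$ form a
$P_\infty$-diagram of $E_\infty$-ring spectra with $G_x$-action, and we set
\[
R_J=\prod_x\left(E_x[g_J^{-1}]\right)^{hG_x}.
\]
These are the global sections of an even-periodic refinement of $U_J$, which
is a noetherian separated Deligne-Mumford stack, flat and affine over
$\mc M_n$. For such a refinement, global sections commute with colimits
\cite[Section 4]{mathew-meier}, and therefore with $E\wedge-$. The stack
$U_J\times_{\mc M_n}\Spec(E_0)$ is an affine scheme. Thus $E_*R_J$ is even
and $E_0R_J$ is the coordinate ring of this scheme, as required.
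\end{proof}

\section{$E(n-1)$-local obstruction theory}\label{sec:obstruction}

In this section we bound the groups $D^{s,t}$ and deduce that the charts can
be realized. The corresponding step in \cite{lawson-naumann} is their
Lemma 5.15.

\subsection{Hochschild homology}

\begin{lem}\label{lem:fibers}
Let $z\colon\Spec(K)\to\mc X$ be a geometric point of height $h$, where
$h=0$ in characteristic zero. Then the derived pullback
$z^*\mb L_{\mc A}$ has homology only in degrees $0\leq i<n-h$.
\end{lem}

\begin{proof}
Let $\mc X_K=\mc X\times_{\mc M_n}\Spec(K)$, which is an affine $K$-scheme
containing the point $z$. Since $\mc A$ is flat, the base change of
$\HH(\mc A)$ to $K$ is the Hochschild complex of $\mc X_K$ over $K$.

If $h=0$, then $\mc X_K$ is a $\mb G_m$-torsor over $\mc X\otimes K$, so it
is smooth of dimension $n$. If $h>0$, then $\mc X_K$ is a limit of finite
\'etale covers of $\mc X_h\otimes K$. In both cases its cotangent complex is
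a vector bundle $\Omega$ of rank $n-h$. The Hochschild-Kostant-Rosenberg
filtration on the Hochschild complex has layers $\Sigma^j\Lambda^j\Omega$ for
$0\leq j\leq n-h$. Removing the layer $j=0$ and desuspending gives the
result.
\end{proof}

\begin{prop}\label{prop:vanishing}
\begin{enumerate}
\item Let $\mc A'\to\mc A_J$ be a restriction map, where $J\neq\{\infty\}$
and $\mc A'$ is either $\mc A$ or $\mc A_I$ for some $I\subseteq J$ with
$\infty\notin I$. Then $D^{s,t}(\mc A',\mc A_J)=0$ unless $s\leq n$ and
$2d\mid t$.
\item For each point $x$ of height $n$, all the groups
$D^{s,t}(\mc A,\mc F(E_x))$ vanish.
\end{enumerate}
\end{prop}

\begin{proof}
Hochschild homology commutes with localization, so in part 1 we may take
$\mc A'=\mc A$. By adjunction,
\[
D^{s,t}(\mc A,\mc A_J)=\Ext^s_{U_J}(\mb L_{\mc A}|_{U_J},\omega^{t/2}).
\]
The condition on $t$ follows from sparseness. Choose a finite $i\in J$, and
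write $U_{\{i\}}=[\Spec(S)/\mb G_m]$. The ring $S$ is finitely generated over
$\Zp$, and $\mb L_{\mc A}$ restricts to a complex of countable graded
$S$-modules. By Lemmas~\ref{lem:fibers} and \ref{lem:pd}, this complex has
projective dimension at most $n$. Projective dimension is the same in the
graded and ungraded senses, and it does not increase under pullback to the
elementary stack $U_J$. This proves part 1.

The groups in part 2 are $\Ext^s_{\pi_0E_x}(L,\pi_tE_x)$, where $L$ is the
pullback of $\mb L_{\mc A}$ to $\pi_0E_x$. Lemma~\ref{lem:fibers} gives
$L\otimes^Lk_x=0$. Thus there are no derived maps from $L$ to a module of
finite length, and hence none to the complete module $\pi_tE_x$.
\end{proof}

\subsection{Objects and attaching maps}

\begin{prop}\label{prop:maps}
For each $I\in P\setminus P_\infty$ there is an even $E$-local
$A_\infty$-ring spectrum $R_I$ with $\mc F(R_I)\cong\mc A_I$. Having chosen
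these, let $J\in P$, and let $R'$ be either a solution or one of the $R_I$
with $I\subseteq J$ and $\infty\notin I$. Then the space of $A_\infty$-maps
$R'\to R_J$ which induce the restriction map is nonempty and
$(n-1)$-connected.
\end{prop}

\begin{proof}
Suppose that $t\geq1$ and that a group $D^{s,t}$ in part 1 of
Proposition~\ref{prop:vanishing} is nonzero. Then $t\geq2d$ and $s\leq n$, so
\[
t-s\geq2d-n\geq n.
\]
In particular, the obstruction groups $D^{t+2,t}$ and $D^{t+1,t}$ of
Theorem~\ref{thm:gh} vanish. This gives the spectra $R_I$. For
$J\neq\{\infty\}$ it also shows that the fibers in the tower for the mapping
space are nonempty and $(n-1)$-connected. Their connectivity tends to
infinity with $t$, so the limit is nonempty and $(n-1)$-connected as well.

If $J=\{\infty\}$, then $R'$ is a solution. By part 2 of
Proposition~\ref{prop:vanishing}, the space of $A_\infty$-maps $R'\to E_x$
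which induce the given map $\mc A\to\mc F(E_x)$ is contractible. It is
preserved by $G_x$, because that map is invariant. The space we want is the
product over $x$ of the homotopy fixed points of these spaces, so it is
contractible.
\end{proof}

The next statement concerns maps of underlying spectra.

\begin{lem}\label{lem:linear}
Let $I\subseteq J$ in $P$, with $\infty\notin I$. A map
$R_I\wedge R_I\to R_J$ is determined up to homotopy by its effect on $\mc F$,
and each component of the space of such maps is $n$-connected.
\end{lem}

\begin{proof}
The Adams-Novikov spectral sequence for this mapping space has $E_2$-term
$\Ext^s_{U_J}(N,\omega^{t/2})$, where $N$ is the pullback of
$\mc A_I\otimes\mc A_I$. The sheaf $N$ is pulled back from a countable flat
module on $U_I$, so it has projective dimension at most one. The $E_2$-term
therefore vanishes unless $s\leq1$ and $2d\mid t$. Thus $\pi_0$ is detected
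on the zero line, and $\pi_i=0$ for $0<i\leq2d-2$. Finally, $2d-2\geq n$.
\end{proof}

\section{$E(n)$-local realization}\label{sec:en}

\begin{thm}\label{thm:general}
Every realization problem of height $n\leq p-1$ has a solution $R$, and any
two solutions are equivalent. The multiplication on $R$ is homotopy
commutative. There is an $A_\infty$-map $R\to\prod_xE_x^{hG_x}$ which
realizes $\widehat{\mc X}\to\mc X$ and is a $K(n)$-localization.
\end{thm}

\begin{proof}
We first extend the diagram of Proposition~\ref{prop:top} to a functor from
$P$ to the $\infty$-category of $A_\infty$-ring spectra, in such a way that
all edges induce restriction maps. On vertices we use the $R_I$ of
Proposition~\ref{prop:maps}. We then proceed over the skeleta of the nerve.

A nondegenerate simplex $J_0\subset\cdots\subset J_m$ which does not lie in
$P_\infty$ has $\infty\notin J_0$ and $m\leq n$. For $m=1$ we must choose a
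map $R_{J_0}\to R_{J_1}$ inducing restriction. For $m\geq2$, the functor on
the boundary of the simplex gives a map from $S^{m-2}$ to the space of maps
$R_{J_0}\to R_{J_m}$ inducing restriction, and an extension over the simplex
is a nullhomotopy of it. Proposition~\ref{prop:maps} shows that all these
choices can be made.

Define $R=\lim_{J\in P}R_J$. This is a finite limit, so there is a spectral
sequence from the derived limits of the $\mc A_J$ to $\mc F_*(R)$. By
Lemma~\ref{lem:cech} it collapses. It shows that $R$ is even and identifies
$\mc F(R)$ with the subalgebra $\mc A\subseteq\prod\mc A_J$. Hence $R$ is a
solution. For $J\neq\{\infty\}$ the stack $U_J$ has no points of height $n$,
so $R_J$ is $K(n)$-acyclic. The projection $R\to R_{\{\infty\}}$ is therefore
a $K(n)$-localization.

Let $R'$ be another solution. For each $J$, consider the space of
$A_\infty$-maps $R'\to R_J$ inducing restriction. These spaces form a
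$P$-diagram, and they are nonempty and $(n-1)$-connected by
Proposition~\ref{prop:maps}. Since the nerve of $P$ has dimension $n$, their
limit is nonempty. A point of the limit is a map $R'\to R$ inducing the
identity of $\mc A$, and such a map is an equivalence of solutions.

It remains to prove homotopy commutativity. The multiplication and its
opposite are two maps of $P$-diagrams of spectra $R_J\wedge R_J\to R_J$.
They have the same effect on $\mc F$. They are homotopic over $P_\infty$,
where the diagram consists of $E_\infty$-ring spectra. The obstruction to
extending this homotopy over a simplex $J_0\subset\cdots\subset J_m$ lies in
$\pi_m$ of the space of maps $R_{J_0}\wedge R_{J_0}\to R_{J_m}$. It vanishes
by Lemma~\ref{lem:linear}. Passing to the limit gives the required homotopy
for $R$.
\end{proof}

\section{The curves $y^{p-1}=f(x)$}\label{sec:curves}

In this section we apply Definition~\ref{defn:realization}, with $n=d$, to
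the stack
\[
\mc C=[\Spec(A)/(\mb G_a\rtimes\mb G_m)]
\]
of the graded Hopf algebroid $(A,\Gamma)$. This stack is smooth of relative
dimension $d-1$ over $\Zp$. The {\em weight} of a homogeneous element is
half of its degree.

\subsection{The formal group}

The function $t=x^{-1/d}$ is a parameter at the point at infinity of
(\ref{eq:curve}), where $y=t^{-p}(1+\sum a_it^{id})^{1/d}$. Up to the unit
$-d$, the integral of $dx/y$ is
\begin{equation}\label{eq:log}
\ell_f(t)=\int_0^t\left(1+a_1u^d+a_2u^{2d}+\cdots+a_pu^{pd}\right)^{-1/d}du.
\end{equation}
Let $\mb G_f$ be the formal group law with this logarithm. The coefficient
of $t^p$ gives $v_1=-a_1/d$. The change of parameter
\begin{equation}\label{eq:translate}
t\mapsto t(1-rt^d)^{-1/d}=t+(r/d)\,t^p+\cdots
\end{equation}
is a strict isomorphism from $\mb G_f$ to $\mb G_{f(x+r)}$.

For smooth curves, the construction in the next proof is that of Gorbounov
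and Mahowald \cite{gorbounov-mahowald}. We need it for the singular curves as
well.

\begin{prop}\label{prop:heights}
The formal group law $\mb G_f$ is defined over $A$. Let $k$ be an
algebraically closed field of characteristic $p$, and let $f$ be a
$k$-point of $\Spec(A)$ which is not of the form $(x-c)^p$. Then $\mb G_f$
has height $h\leq d$, and the differentials of $v_1,\ldots,v_{h-1}$ on
$\Spec(A\otimes k)$ are linearly independent at $f$.
\end{prop}

\begin{proof}
Write $f=\prod_{i=1}^l(x-e_i)^{m_i}$ with the $e_i$ distinct, so that
$2\leq l\leq p$. Suppose first that every $m_i$ is less than $d$. Lift the
$e_i$ to $W(k)$, and let $\tilde e_i=e_i+\varepsilon_i$ over
$S=W(k)[\![\varepsilon_1,\ldots,\varepsilon_l]\!]$. The equation
$y^d=\prod(x-\tilde e_i)^{m_i}$ defines a smooth projective curve $D$ over
$S$. It is a tame $\mu_d$-cover of $\mb P^1$, branched at the $\tilde e_i$
and totally ramified at $\infty$.

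Let $\chi$ be the character by which $\mu_d$ acts on $dx/y$. It is faithful
and there are $l+1$ branch points, so the $\chi$-part of $H^1_{\rm dR}(D)$
has rank $l-1$. Computing orders at the branch points gives bases
\[
H^0(D,\Omega^1)_\chi=\left\langle\frac{dx}{y}\right\rangle,\qquad
H^0(D,\Omega^1)_{\chi^{-1}}=
\left\langle\frac{x^jy\,dx}{\prod(x-\tilde e_i)}\ \middle|\ 0\leq j\leq l-3
\right\rangle.
\]
Since $\mu_d\subseteq\mb Z_p^\times$, the $p$-divisible group of the
Jacobian has a summand $\mb H$ corresponding to $\chi$. It has dimension $1$
and height $l-1$. The form $dx/y$ does not vanish at $\infty$. Hence the
Abel-Jacobi map, followed by projection, identifies the formal neighborhood
of $\infty$ with the formal group of $\mb H$. The logarithm of this formal
group is (\ref{eq:log}).

When all $m_i=1$, this shows that the coefficients of $\mb G_f$, which lie in
$A\otimes\mb Q$, are integral at every $W(k)$-point where $\Delta$ is a unit.
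The reductions of these points are Zariski dense, so the coefficients lie in
$A$. In general it shows that $h\leq l-1\leq d$.

The products of the two bases above are the forms
$x^jdx^2/\prod(x-\tilde e_i)$ with $0\leq j\leq l-3$. They are a basis of the
quadratic differentials on $\mb P^1$ with at most simple poles at the branch
points. That space is the cotangent space of the moduli of $l+1$ points on
$\mb P^1$. This multiplication map is dual to the $\chi$-part of the
Kodaira-Spencer map, which is therefore surjective. By Grothendieck-Messing
theory \cite{messing}, every deformation of $\mb H_k$ over the dual numbers
occurs in our family. The connected part of $\mb H_k$ is a direct summand, so
every first-order deformation of the formal group occurs too. The elements
$v_1,\ldots,v_{h-1}$ are coordinates on the tangent space of the Lubin-Tate
space modulo $p$. Their differentials are thus independent on
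$\Spec(S/p)$, and a fortiori on $\Spec(A\otimes k)$.

In the remaining case $f=(x-e_1)^d(x-e_2)$. Then $a_1=e_1-e_2\neq0$, so
$h=1$ and there is nothing more to prove.
\end{proof}

We now have a map $\mc C\to\Mfg$. Write $MU_*MU=MU_*[b_1,b_2,\ldots]$. By
(\ref{eq:translate}), translation by $r$ changes the element $b_d$ of
$A\otimes_{MU_*}MU_*MU$ by a unit multiple of $r$. Hence $\mb G_a$ acts
freely, with quotient
\[
\Lambda_*\cong A[b_i\mid i\neq d].
\]
Thus $\mc C\to\Mfg$ is affine, the direct image of $\mc O_{\mc C}$ is the
sheaf associated to $\Lambda_*$, and
\[
\Ext^{s,2k}_{MU_*MU}(MU_*,\Lambda_*)=H^s(\mc C,\omega^k)
=\Ext_\Gamma^{s,2k}(A,A).
\]

Let $\mc X\subseteq\mc C$ be the preimage of $\mc M_d$. By
Proposition~\ref{prop:heights}, it is obtained by removing the point $x^p$ of
characteristic $p$, where the formal group is additive.

\begin{rmk}\label{rmk:wild}
A geometric point $f$ has nontrivial stabilizer scheme in $\mb G_a$ only in
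characteristic $p$, and only when $f=x^p-cx+c'$. For $c=0$ this is the point
that we have removed. For $c\neq0$ it is isomorphic to the point $x_0$ given
by $x^p-x$, whose automorphism group is $C_p\rtimes C_{d^2}$. This group acts
faithfully on the formal group. A formal group of finite height has an
automorphism of order $p$ only if $d$ divides the height, so $x_0$ has height
$d$. Every other point of height $d$ has an automorphism group of order prime
to $p$.
\end{rmk}

\subsection{A finite cover}

Let $B=A/(a_p)=\Zp[a_1,\ldots,a_d]$. A polynomial with a marked root $e$ has
a unique translate for which $e=0$. Therefore
\[
\nu\colon[\Spec(B)/\mb G_m]\longrightarrow\mc C
\]
is finite and flat of degree $p$. The vector bundle $V=\nu_*\mc O$
corresponds to the comodule $A[e]/(f(e))$. This has basis $1,e,\ldots,e^d$,
and translation acts by $e\mapsto e-r$. The cohomology
$H^*(\mc C,V\otimes\omega^k)$ is the weight $k$ part $B_k$ of $B$, in degree
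zero.

Let $\tau\colon V\to\omega^{-d^2}$ take the coefficient of $e^d$. Since
$1,\ldots,d$ are units, there is an exact sequence
\begin{equation}\label{eq:periodic}
0\to\mc O\to V\xrightarrow{\ \partial/\partial e\ }V\otimes\omega^{-d}
\xrightarrow{\ \tau\ }\omega^{-pd}\to0.
\end{equation}

\begin{prop}\label{prop:isproblem}
The map $\mc X\to\mc M_d$ is a realization problem of height $d$.
\end{prop}

\begin{proof}
Condition (a) is Proposition~\ref{prop:heights}. Condition (b) holds because
$A$ and $\Gamma$ lie in degrees divisible by $2d$.

For (c), let $g_0=p$. For $1\leq i<d$ let $g_i\in H$ be the norm along $\nu$
of the Hazewinkel generator $v_i\in B$. At a point $f$ of height at least $i$,
the value of $v_i$ is unchanged by translation, so $g_i(f)=v_i(f)^p$. The
common zeros of the $g_i$ on $\mc C$ are thus the points of height at least
$d$. We must show that the locus $g\neq0$ is elementary when $g$ is one of the
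$g_i$.

The image $\mf a=\tau(B)$ of $\tau$ on global sections is an ideal of $H$.
Multiplication by $\tau(b)$ factors through a twist of $V$, so $\mf a$
annihilates $H^1(\mc C,\omega^*)$. Let $f$ be a point over an algebraically
closed field $k$ with $g(f)\neq0$. By Remark~\ref{rmk:wild}, the orbit map
$e\mapsto f(x+e)$ is a monomorphism. Its restriction to the finite scheme
$\Spec\,k[e]/(f(e))$ is then a closed immersion into $\Spec(B\otimes k)$. So
$B\otimes k\to k[e]/(f(e))$ is onto, and some element of $\mf a$ is nonzero at
$f$.

It follows that $\mf a$ generates the unit ideal of $B[g^{-1}]$. Each element
of $B$ satisfies its characteristic polynomial along $\nu$, so $B$ is integral
over $H$. Hence $\mf a$ generates the unit ideal of $H[g^{-1}]$, and
$H^1(\mc C,\omega^*)[g^{-1}]=0$. In particular the cocycle $r$ becomes a
coboundary: there is an element $s\in A[g^{-1}]$ of weight $d$ with
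$\eta_R(s)=s+r$. The locus $g\neq0$ is therefore
$[\Spec(A[g^{-1}]/(s))/\mb G_m]$.
\end{proof}

\subsection{Cohomology}

Put $w_{2i}=ipd$ and $w_{2i+1}=ipd+d$. Splicing copies of
(\ref{eq:periodic}) gives a resolution of $\mc O$ whose $s$'th term is
$V\otimes\omega^{-w_s}$. Let $\beta\in H^2(\mc C,\omega^{pd})$ be the class of
the extension (\ref{eq:periodic}). Let
$Q=\mc O_{\widehat{\mc X}}/\mc O_{\mc X}$, viewed as a sheaf on $\mc X$. The
map $\mc O_{\mc X}\to\mc O_{\widehat{\mc X}}$ is injective because $\mc X$ is
integral.

\begin{lem}\label{lem:cohomology}
\begin{enumerate}
\item The group $H^s(\mc C,\omega^k)$ vanishes for $k<w_s$. Multiplication by
$\beta$ is an isomorphism $H^s(\mc C,\omega^*)\to H^{s+2}(\mc C,\omega^*)$ for
$s\geq1$.
\item The map $H^s(\mc C,\omega^k)\to H^s(\mc X,\omega^k)$ is an isomorphism
for $k>w_s-pd^2$.
\item The group $H^s(\mc X,\omega^k)$ vanishes if $s\leq d$ and
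$-2d^2\leq2k-s<0$.
\item The group $H^s(\mc X,Q\otimes\omega^k)$ vanishes unless $s<d$ and
$d\mid k$. Hence $H^s(\mc X,\omega^k)\cong H^s(\widehat{\mc X},\omega^k)$ for
$s>d$.
\end{enumerate}
\end{lem}

\begin{proof}
The twists of $V$ are acyclic on $\mc C$. Thus $H^s(\mc C,\omega^k)$ is a
subquotient of $B_{k-w_s}$, and (\ref{eq:periodic}) gives the periodicity.
This is part 1.

The preimage of $\mc C\setminus\mc X$ in $\Spec(B)$ is, as a set, the ideal
$\mf m=(p,a_1,\ldots,a_d)$. The local cohomology of $B$ at $\mf m$ is
concentrated in degree $d+1$, and in weights at most
\[
-(d+2d+\cdots+d\cdot d)=-pd^2/2.
\]
By the resolution, the cohomology of $\omega^k$ in degree $s+1$ with supports
in $\mc C\setminus\mc X$ therefore vanishes unless $s\geq d$ and
$k\leq w_{s-d}-pd^2/2$. As $d$ is even, this last bound equals $w_s-pd^2$. The
long exact sequence of local cohomology now gives part 2, since
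$w_{s-1}\leq w_s$.

In part 3 we have $k\geq-d^2>-pd^2/2\geq w_s-pd^2$ and $k<s/2\leq w_s$. The
claim follows from parts 1 and 2.

By Lemma~\ref{lem:cech}, the cohomology of $Q\otimes\omega^k$ is that of the
cone of a map between the \v Cech complexes of $\omega^k$ for
$g_0,\ldots,g_{d-1}$ on $\mc X$ and on $\widehat{\mc X}$. All the charts
involved are elementary, so both complexes lie in degrees $0,\ldots,d-1$. They
vanish unless $d\mid k$, by sparseness. This proves part 4.
\end{proof}

\section{Connective covers and the proof of Theorem \ref{thm:main}}
\label{sec:proof}

Let $R$ be the solution for $\mc X$ given by Theorem~\ref{thm:general} and
Proposition~\ref{prop:isproblem}, and let $\widehat R=\prod_xE_x^{hG_x}$. We
define
\[
eo_{p-1}=\tau_{\geq0}R.
\]
This is a homotopy commutative $A_\infty$-ring spectrum. In
Section~\ref{subsec:gap} we show that $R$ has a gap in its homotopy, and in the
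remaining two sections we deduce the theorems.

\subsection{The gap}\label{subsec:gap}

For $x\neq x_0$, the higher cohomology of $G_x$ with coefficients in
$\pi_*E_x$ vanishes by Remark~\ref{rmk:wild}. For $x=x_0$ we may take
$k_x=\mb F_{p^d}$. Then $G=G_{x_0}$ is an extension of the Galois group by the
maximal finite subgroup $C_p\rtimes C_{d^2}$ of the stabilizer group, and we
write $EO_{p-1}=E_{x_0}^{hG}$. Its Adams-Novikov spectral sequence is the
homotopy fixed point spectral sequence, which was computed by Hopkins and
Miller.

\begin{thm}[{\cite[Section 2]{nave}, \cite[Section 2]{hms}}]\label{thm:hm}
The quotient of $H^*(G,\pi_*E_{x_0})$ by the image of the transfer is
\[
\mb F_p[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2),
\]
with $\alpha$, $\beta$, and $\Delta$ in the bidegrees $(s,t)=(1,2d)$,
$(2,2pd)$, and $(0,2pd^2)$. Transfers, $\alpha$, $\beta$, and $\Delta^{\pm p}$
are permanent cycles. Up to units, the differentials are generated
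multiplicatively by
\[
d_{2d+1}(\Delta)=\alpha\beta^d,\qquad
d_{2d^2+1}(\alpha\Delta^d)=\beta^{d^2+1}.
\]
\end{thm}

The references use the Honda formal group. The statement holds for our form of
it too, because it can be checked after extension of scalars to
$W(\overline{\mb F}_p)$, where the two agree. The discriminant is a unit at
$x_0$, so it can serve as the class $\Delta$. We check in
Section~\ref{subsec:homotopy} that the two uses of the symbol $\beta$ agree up
to a unit; this is not needed before then.

The monomial $\alpha^\epsilon\beta^i\Delta^l$ has filtration $s=\epsilon+2i$ and
weight $w_s+lpd^2$. The classes of positive filtration which survive to
$E_\infty$ are
\begin{equation}\label{eq:survivors}
\beta^i\Delta^{pl}\quad(1\leq i\leq d^2),\qquad
\alpha\beta^i\Delta^l\quad(0\leq i<d,\ l\not\equiv-1\bmod p),
\end{equation}
with $l\in\mb Z$.

\begin{prop}\label{prop:gap}
We have $\pi_jR=0$ for $-2d^2\leq j<0$.
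\end{prop}

\begin{proof}
We begin with two consequences of Theorem~\ref{thm:hm}.

First, $\pi_j\widehat R$ has no nonzero elements of positive filtration for $j$
in the given range. Indeed, the highest classes of (\ref{eq:survivors}) in
negative stems are $\beta^{d^2}\Delta^{-p}$ and $\alpha\beta^{d-1}\Delta^{-2}$.
Both lie in stems below $-2pd^2$.

Second, if $s<d$ and $-2d^2<2k-s\leq0$, then every class in
$H^s(\widehat{\mc X},\omega^k)$ is a permanent cycle. For $s>0$ the group is
zero. A monomial with $l\geq0$ lies in a positive stem, and one with $l<0$ has
weight less than $-pd^2/2$, because $w_s<pd^2/2$. For $s=0$, a class on the
factor $x_0$ is the sum of a transfer and a multiple of $1$, and the other
factors have no differentials.

Now let $\xi\in\pi_jR$. By part 3 of Lemma~\ref{lem:cohomology}, $\xi$ has
positive filtration. Its image in $\pi_j\widehat R$ is then zero, by the first
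observation. Thus $\xi$ is the boundary of an element $\eta\in\pi_{j+1}C$, where
$C$ is the cofiber of $R\to\widehat R$.

The Adams-Novikov $E_2$-term of $C$ is $H^s(\mc X,Q\otimes\omega^k)$. By part 4
of Lemma~\ref{lem:cohomology}, it supports no differentials and has at most one
nonzero group in each stem. If that stem is empty, then $\xi=0$. Otherwise
\[
\pi_{j+1}C\cong H^s(\mc X,Q\otimes\omega^k)
\]
for one pair $(s,k)$ with $s<d$ and $2k-s=j+1$. The connecting homomorphism
takes this group to $H^{s+1}(\mc X,\omega^k)$, which vanishes by part 3 of the
lemma. So the class detecting $\eta$ comes from
$H^s(\widehat{\mc X},\omega^k)$. By the second observation it is the image of a
permanent cycle. That cycle is represented by an element of
$\pi_{j+1}\widehat R$, which must map to $\eta$ because $\pi_{j+1}C$ has only
one filtration quotient. Hence $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

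Let $C\alpha_1=S^0\cup_{\alpha_1}e^{2d}$. Since $d!$ is a unit, the symmetrizing
idempotent splits off a summand $X_p$ of the $d$-fold smash power of
$C\alpha_1$. It has one cell in each of the dimensions $0,2d,\ldots,2d^2$.

The class $\alpha_1$ is detected by the cocycle $(\eta_R(v_1)-v_1)/p$. Its image
in $\Gamma$ is $-r/d$, because $v_1=-a_1/d$ and $\eta_R(a_1)=a_1+pr$. The vector
bundle on $\mc C$ defined by $MU_*C\alpha_1$ is therefore isomorphic to the
subbundle of $V$ spanned by $1$ and $e$. The bundle defined by $MU_*X_p$ is the
$d$'th symmetric power of this one, which is $V$.

For any spectrum $Z$, the edge homomorphism for $R\wedge Z$ gives a natural map
\[
\rho_Z\colon\pi_t(eo_{p-1}\wedge Z)\longrightarrow H^0(\mc X,\mc F_t(Z)).
\]
The complement of $\mc X$ in $\mc C$ has codimension at least two. If $MU_*Z$ is
free, the target is thus the same as the group of sections over $\mc C$. In
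particular, $\rho_{MU}$ is a map of comodule algebras
$MU_*(eo_{p-1})\to\Lambda_*$.

\begin{prop}\label{prop:bordism}
The maps $\rho_{X_p}$ and $\rho_{MU}$ are isomorphisms.
\end{prop}

\begin{proof}
The Adams-Novikov $E_2$-term of $R\wedge X_p$ is $H^*(\mc X,V\otimes\omega^*)$.
It consists of $B$ on the zero line, and of the local cohomology of $B$ on the
line $s=d$ in weights at most $-pd^2/2$. So the edge homomorphism identifies
$\pi_{\geq0}(R\wedge X_p)$ with $B$. By Proposition~\ref{prop:gap}, the homotopy
of $\tau_{<0}R$ lies in degrees below $-2d^2$. As $X_p$ has dimension $2d^2$,
the homotopy of $(\tau_{<0}R)\wedge X_p$ lies in negative degrees. Therefore
\[
eo_{p-1}\wedge X_p\simeq\tau_{\geq0}(R\wedge X_p),
\]
and $\rho_{X_p}$ is an isomorphism.

Let $Z$ be a finite complex with even cells. We show by induction on the cells
that $\rho_{X_p\wedge Z}$ is an isomorphism. Attaching a cell gives a short
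exact sequence on the source, because the homotopy groups involved are even. It
gives a short exact sequence on the target, because the tensor product of $V$
with any sheaf is acyclic on $\mc C$. The five lemma completes the induction.

Passing to the colimit over skeleta, we find that $\rho_{X_p\wedge MU}$ is an
isomorphism. Since $X_p$ has even cells, $MU$ is a retract of $X_p\wedge MU$.
So $\rho_{MU}$ is an isomorphism as well.
\end{proof}

This gives the assertions of Theorem~\ref{thm:main} about $MU_*(eo_{p-1})$ and
$X_p$. It also shows that $eo_{p-1}\to R$ is an $E$-localization. By
Theorem~\ref{thm:general} the $K(p-1)$-localization of $eo_{p-1}$ is
$\widehat R$, and $EO_{p-1}$ is one of its factors.

Finally, let $R'$ be a connective $A_\infty$-ring spectrum with
$MU_*R'\cong\Lambda_*$ as comodule algebras. Its $E$-localization is a solution
for $\mc X$, so it is equivalent to $R$ as a solution by
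Theorem~\ref{thm:general}. The resulting $A_\infty$-map $R'\to R$ lifts to the
connective cover $eo_{p-1}$. The composite
\[
\Lambda_*\cong MU_*R'\longrightarrow MU_*(eo_{p-1})
\xrightarrow{\ \rho_{MU}\ }\Lambda_*
\]
is the identity. Thus $R'\to eo_{p-1}$ is an $MU_*$-isomorphism of connective
$p$-local spectra, and hence an equivalence. This proves
Theorem~\ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:homotopy}}\label{subsec:homotopy}

Consider the restriction map
\begin{equation}\label{eq:restrict}
H^s(\mc C,\omega^k)\longrightarrow H^s(G,\pi_{2k}E_{x_0}).
\end{equation}
Suppose $s>d$. By parts 1, 2, and 4 of Lemma~\ref{lem:cohomology}, this map is
an isomorphism for $k\geq w_s$, and its source vanishes for $k<w_s$. It is
therefore injective, and its image is spanned by the monomials
$\alpha^\epsilon\beta^i\Delta^l$ with $l\geq0$.

Multiplication by $\beta\in H^2(\mc C,\omega^{pd})$ is bijective on these
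nonzero groups. So this class restricts to a unit multiple of the class $\beta$
of Theorem~\ref{thm:hm}. Both sides of (\ref{eq:restrict}) are periodic under
$\beta$ for $s\geq1$, and the same description of the map follows for all
$s\geq1$. This proves part 1, with $\alpha$ a generator of
$H^1(\mc C,\omega^d)$.

Next compare the Adams-Novikov spectral sequences of $eo_{p-1}$ and $EO_{p-1}$.
We claim that the map is injective in positive filtration on every page. We have
just shown this for $E_2$, so assume it up to $E_m$. Suppose that a class $\xi$
of positive filtration on $E_m$ maps to a nonzero boundary. By
Theorem~\ref{thm:hm}, its image is hit by a multiple of a monomial with a larger
exponent of $\Delta$. That monomial comes from $H^*(\mc C,\omega^*)$. By
injectivity on the pages up to $E_m$, it survives to $E_m$ for $eo_{p-1}$ and
hits $\xi$ there. So the map is injective in positive filtration on $E_{m+1}$.

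The differentials for $eo_{p-1}$ are thus the restrictions of those in
Theorem~\ref{thm:hm}. In positive filtration the survivors are the classes
(\ref{eq:survivors}) with $l\geq0$. They lie in distinct stems, since $pd-1$ is
prime to $pd$. As $H$ is torsion-free, they detect a basis of the torsion
subgroup, which proves part 2.

On the zero line, an element $b\in H$ supports a differential exactly when its
image modulo transfers is a nonzero multiple of $\Delta^l$ with $p\nmid l$. In
degree $2pd^2l$, that image is nonzero if and only if $b\beta\neq0$. This proves
part 3.

\end{document}
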